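# A power-law rate of convergence for minimal surfaces in first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of $\mathbb Z^d$ i.i.d. capacities. The minimal capacity of a surface spanning a flat contour of size $n$ is asymptotic to the flow constant times the enclosed area. We prove that the error is $O(n^{d-2+1/d}(\log n)^{1/d})$. This holds in every dimension and direction, for every law with a second moment and a nonzero flow constant. In directions of curvature, we deduce that the mean height of the minimal surface is at most $n^{(d+1)/(2d)}$, up to a logarithm. The proof studies a subadditive Dirichlet energy and frees its boundary datum, as Armstrong and Smart do, but rests on an entropy bound and needs no strict convexity. It also gives an algebraic rate in the cell formula for all convex integrands of $p$-growth.

## 1. Introduction

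### The model

Let $d\ge2$. Let $(a_e)$ be i.i.d. nonnegative capacities on the edges of $\mathbb Z^d$, with $\mathbb E a_e^2<\infty$. For a finite set $D\subset\mathbb Z^d$, let $\mathcal E(D)$ be the set of edges with both ends in $D$. Let $\partial D$ be the set of vertices of $D$ with a neighbour outside $D$. For $e=\{x,x+\mathbf e_i\}$ put $\nabla u(e)=u(x+\mathbf e_i)-u(x)$, and for $t\ge0$ put
$$H_D^t(u)=\sum_{e\in\mathcal E(D)}(a_e+t)|\nabla u(e)|,\qquad V_D(u)=\sum_{e\in\mathcal E(D)}|\nabla u(e)|.$$
The index $t$ always means that all capacities are raised by $t$. We omit it when $t=0$.

Fix an orthonormal basis $v_1,\dots,v_{d-1},v$ of $\mathbb R^d$. Set $\chi(x)=\mathbf 1_{\{x\cdot v>0\}}$ and
$$B(r,h)=\{x\in\mathbb Z^d:\ |x\cdot v_i|\le r\text{ for } i<d,\ |x\cdot v|\le h\},\qquad B(r)=B(r,r).$$
For an integer $n$, the capacity of the minimal surface is
$$\tau^t(n,h)=\min\{H^t_{B(n,h)}(u):\ u:B(n,h)\to\{0,1\},\ u=\chi\text{ on }\partial B(n,h)\}.$$
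By the coarea formula, allowing real-valued $u$ gives the same minimum. The quantity $\tau$ is also the maximal flow between the two halves of the boundary. Edges with $\nabla u\ne0$ are called *cut edges*. Let $S(n,h)$ be the least number of cut edges of a minimizer for $\tau(n,h)$.

Unless stated otherwise, constants depend only on $d$ and the law of $a_e$. We use two facts from Rossignol and Théret [RT, §3.3 and §4].

**(F1)** The *flow constant* $\nu_t(v)=\lim_n(2n)^{1-d}\,\mathbb E\tau^t(n,n)$ exists and does not depend on the $v_i$. One has
$$\mathbb E\tau(n,h)\ge\nu(v)(2n)^{d-1}-Cn^{d-2}.$$
The homogeneous extension of $\nu$ to $\mathbb R^d$ is a norm if
$$\mathbb P(a_e>0)>p_c(d),\tag{1}$$
where $p_c(d)$ is the bond percolation threshold. Otherwise $\nu=0$.

**(F2)** (Zhang's bound [Zh], in the form of [RT, Proposition 4.2].) Under (1), for $h>2\sqrt d$ and all $k$,
$$\mathbb P\big(S(n,h)\ge k,\ \tau(n,h)\le ck\big)\le Ce^{-ck}.$$
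Summing over $k$ gives $\mathbb ES(n,h)\le C\,\mathbb E\tau(n,h)+C\le Cn^{d-1}$. This is trivial when the capacities are bounded away from zero.

In [RT], boundary vertices lying exactly on the hyperplane are left free. This changes $\mathbb E\tau$ by $O(n^{d-2})$. Moreover, our $\tau$ is exactly theirs for a cylinder shifted and lengthened by a tiny amount. So both facts apply.

### Previous results

The law of large numbers is due to Kesten [Ke], Zhang [Zh] and Rossignol–Théret [RT]. Cerf and Théret [CT] extended it to general domains. Fluctuations around the mean are bounded in [RT], [BR] and [DG].

The open problem is to bound the *mean* from above. For $d=2$, cuts are dual paths. For point-to-point passage times, Alexander [Al] proved the error bound $\sqrt n\log n$, later improved to $\sqrt{n\log n}$ [Te, DK]. For $d\ge3$, the best upper bound I know of is $o(n^{d-1})$.

Bach and Ruf [BR, Introduction] raise this problem for random interfacial energies. They note that Alexander's method does not adapt well beyond $d=2$. They also describe rates for the minimizers themselves as a very challenging problem.

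For the height of the surface, Newman and Piza [NP] proved the exponent bound $3/4$ for geodesics in directions of curvature. For $d\ge4$, localization is known in coordinate directions under weak disorder [BGP]. Power bounds are known for a different model, of graphs with quadratic elastic energy [DEHP].

### New results

Write $\delta_n=n^{-(d-1)/d}(\log n)^{1/d}$.

**Theorem 1.** Assume (1). For every orthonormal basis and all $h\ge n\ge n_0$,
$$\big\|\tau(n,h)-\nu(v)(2n)^{d-1}\big\|_{L^2(\mathbb P)}\le Cn^{d-1}\delta_n=Cn^{d-2+1/d}(\log n)^{1/d}.$$
In particular, the same bound holds for $|\mathbb E\tau(n,h)-\nu(v)(2n)^{d-1}|$.

Lattice effects produce an error of order $n^{d-2}$ even for constant capacities. So the exponent is within $1/d$ of the best possible one.

Call $v$ a *direction of curvature* if there are $q\in\mathbb R^d$ and $c_*>0$ with $q\cdot v=\nu(v)$ and
$$\nu(\xi)\ge q\cdot\xi+c_*(|\xi|-\xi\cdot v)\qquad\text{for all }\xi\in\mathbb R^d.\tag{2}$$
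Under (1) such directions always exist. Any minimizer $v$ of $\nu$ on the unit sphere works, with $q=\nu(v)v$ and $c_*=\nu(v)$.

**Theorem 2.** Assume (1), and let $v$ be a direction of curvature. Let $u_n$ be a minimizer for $\tau(n,n)$ with the fewest cut edges, selected by any measurable rule. Then, with $C$ depending also on $q$ and $c_*$,
$$n^{1-d}\,\mathbb E\sum_{x\in B(n)}|u_n(x)-\chi(x)|\le Cn\sqrt{\delta_n}=Cn^{\frac{d+1}{2d}}(\log n)^{\frac1{2d}}.$$
If the capacities lie in a compact subset of $(0,\infty)$, then the maximal distance from a cut edge to $v^\perp$ has expectation at most $Cn\,\delta_n^{1/(2d)}$.

For $d=3$, up to logarithms, the energy error is at most $n^{4/3}$ and the mean height is at most $n^{2/3}$.

The method also applies to bulk energies. Let $1<p<\infty$. Let $f(x,\xi)$ be a random Carathéodory function on $\mathbb R^d\times\mathbb R^{k\times d}$, convex in $\xi$, with
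$$|\xi|^p\le f(x,\xi)\le\Lambda(1+|\xi|^p).$$
Assume, as in [AS], that its law is $\mathbb Z^d$-stationary with unit range of dependence. For integers $L$, set
$$F_L(\xi)=\mathbb E\min_{w\in W_0^{1,p}((0,L)^d;\mathbb R^k)}L^{-d}\int_{(0,L)^d}f(x,\xi+\nabla w)\,dx.$$
The homogenized integrand is $\bar f=\lim_LF_L=\inf_LF_L$ [DM].

**Theorem 3.** There are $\alpha>0$ and $C$, depending only on $d,k,p,\Lambda$, such that
$$0\le F_L(\xi)-\bar f(\xi)\le C(1+|\xi|^p)L^{-\alpha}.$$

Earlier rates in random media assume uniform convexity [AS, FN] or nondegenerate monotonicity [CG]. Theorem 3 covers the degenerate $p$-Laplacian, as well as integrands that are not strictly convex.

I do not claim that these exponents are sharp. I do not treat partitions into more than two phases, which [BR] also considers.

### The idea

Armstrong and Smart [AS] pair the subadditive Dirichlet energy with a superadditive dual. The dual is obtained by removing the boundary condition and subtracting a linear term. A rate follows once the two quantities are shown to be close. Their proof of closeness uses uniform convexity, which fails here.

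We follow them in freeing the boundary datum, and then average over translates. The *expected* Dirichlet energy is a deterministic convex function of the whole boundary datum. Its subgradient at the affine datum resembles their linear term. The error is then controlled by the largest deviation of the Dirichlet energy below its mean, over all boundary data. This deviation is small because boundary data have little entropy.

Counting boundary curves goes back to [Ke]. Replacing the pieces of a large minimizer by their means goes back to [Al].

## 2. The expected Dirichlet energy

Put $K=(\mathbb E(a_e+1)^2)^{1/2}$, $\kappa=2dK$ and $\ell_\xi(x)=\xi\cdot x$. For a real function $g$ on $\partial D$, define
$$m^t(D,g)=\min_{u:D\to\mathbb R}\Big\{H_D^t(u)+\kappa\sum_{x\in\partial D}|u(x)-g(x)|\Big\},\qquad M^t(D,g)=\mathbb E\,m^t(D,g).$$
By truncation, we may choose minimizers with values in $[\min g,\max g]$. We choose them to depend measurably on the capacities in $\mathcal E(D)$ only.

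When $u$ is random, $M^t(D,u)$ means the deterministic function $M^t(D,\cdot)$ evaluated at $u|_{\partial D}$.

The function $M^t(D,\cdot)$ is convex, positively homogeneous, and unchanged by adding constants. It satisfies $M^t(D+z,g)=M^t(D,g(z+\cdot))$ for $z\in\mathbb Z^d$, and
$$|M^t(D,g)-M^t(D,g')|\le\kappa\sum_{\partial D}|g-g'|.\tag{3}$$
Testing with the level sets $\mathbf 1_{\{u>s\}}$ of a minimizer gives
$$\int_{\mathbb R}M^t(D,\mathbf 1_{\{g>s\}})\,ds\le M^t(D,g).\tag{4}$$

Let $T^t(n)=(2n)^{1-d}\,\mathbb E\tau^t(n,n)$ and $D_n=B(n-d-1,n/4)$.

**Lemma 4.** For $0\le t\le1$ and $n\ge n_0$,
$$T^t(n)\le|D_n|^{-1}M^t(D_n,\ell_v)+C/n.$$

*Proof.* Let $|s|\le n/4-d-1$. Choose $y\in\mathbb Z^d$ with $|y+sv|\le\sqrt d/2$. Then $D'=D_n+y$ lies in $B(n)\setminus\partial B(n)$. Take a minimizer $u$ for $m^t(D',\chi)$ and extend it by $\chi$. It is admissible for $\tau^t(n,n)$.

For $e\notin\mathcal E(D')$, the capacity $a_e+t$ is independent of $u$ and has mean at most $K$. Also $|\nabla u(e)|\le|\nabla\chi(e)|+|\nabla(u-\chi)(e)|$. The last terms sum to at most $2d\sum_{\partial D'}|u-\chi|$. At most $Cn^{d-2}$ edges of $\mathcal E(B(n))\setminus\mathcal E(D')$ have $\nabla\chi\ne0$. Hence
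$$\mathbb E\tau^t(n,n)\le M^t(D',\chi)+Cn^{d-2}\le M^t(D_n,\mathbf 1_{\{\ell_v>s\}})+Cn^{d-2}.$$
The second step uses (3): the functions $\chi(y+\cdot)$ and $\mathbf 1_{\{\ell_v>s\}}$ differ at $O(n^{d-2})$ points of $\partial D_n$.

Integrate over $s$ and use (4). Since $|D_n|=\frac n2(2n)^{d-1}+O(n^{d-1})$ and $T^t(n)\le C$, the lemma follows. ∎

The next lemma is a convex infimum-convolution inequality in the spirit of Maurey [Ma]. It needs no bound on the size of the cut. Wouts [Wo] avoids such bounds in a related way.

**Lemma 5.** If $0\le t\le1$, $0<\delta\le1$ and $0\le g\le1$, then
$$\mathbb E\exp\Big(\delta K^{-2}\big(M^t(D,g)-m^{t+\delta}(D,g)\big)\Big)\le1.$$

*Proof.* Put $\lambda=\delta/K^2$ and $\zeta=a_e+t$. We first show that every concave, nondecreasing, $1$-Lipschitz function $F$ on $[0,\infty)$ satisfies
$$\mathbb E e^{-\lambda F(\zeta+\delta)}\le e^{-\lambda\mathbb EF(\zeta)}.\tag{5}$$
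Let $X=F(\zeta+\delta)$, and let $s\in[0,1]$ be the right derivative of $F$ at $\zeta+\delta$. Let $(\zeta',X')$ be an independent copy of $(\zeta,X)$. Concavity gives
$$F(\zeta)\le X-\delta s,\qquad X'-X\le s(\zeta'-\zeta)\le s\zeta'.$$
Therefore $\operatorname{Var}X=\mathbb E(X'-X)_+^2\le K^2\mathbb Es$, and $\lambda(\mathbb EX-X)\le\lambda K\le1$. Since $e^y\le1+y+y^2$ for $y\le1$,
$$\mathbb Ee^{-\lambda X}\le\exp(-\lambda\mathbb EX+\lambda^2K^2\mathbb Es)=\exp\big(-\lambda\mathbb E(X-\delta s)\big).$$
This proves (5).

As a function of the capacities, $m(D,g)$ is a minimum of affine functions with slopes in $[0,1]$. So it is concave, nondecreasing and $1$-Lipschitz in each capacity. These properties survive averaging over other capacities. Apply (5) to one edge at a time. ∎

## 3. Replacing the energy by its mean

Write $\delta(L,R)=L^{-(d-1)/d}(\log R)^{1/d}$.

**Proposition 6.** There are constants $L_0,C_1$ with the following property. Let $0\le t\le1$ and $L_0\le L\le R$, with $\delta=\delta(L,R)\le1$. Let $D=P\cap\mathbb Z^d$, where $P\ni0$ is a closed rectangular box of any orientation with sides in $[L/2,2L]$. Let $Z\subset\mathbb Z^d$ satisfy $|Z|\le R^d$. Let $W$ be a finite set containing all lattice points within distance $C_1L$ of $Z$.

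Then every random $u:\mathbb Z^d\to\{0,1\}$, with arbitrary dependence on the capacities, satisfies
$$\mathbb E\Big[\frac1{|D|}\sum_{z\in Z}M^t(D+z,u)\Big]\le\mathbb EH_W^{t+C_1\delta}(u)+1.$$

*Proof.* **Step 1: coarse graining.** Let $b=\lceil\delta L\rceil\le2\delta L$. Partition space into blocks $by+[0,b)^d$, $y\in\mathbb Z^d$. Two blocks are adjacent if they share a face. On each block, let $\hat u$ be the majority value of $u$, with ties resolved as $1$.

The $\ell^1$ Poincaré inequality on a lattice box $\Gamma$ with sides at most $2b$ gives
$$\min\big(|\Gamma\cap\{u=0\}|,\ |\Gamma\cap\{u=1\}|\big)\le Cb\,V_\Gamma(u).$$
Apply this to one block $\Gamma$, and to two adjacent blocks $\Gamma,\Gamma'$. We obtain
$$\sum_\Gamma|u-\hat u|\le Cb\,V_\Gamma(u),\qquad \mathbf 1_{\{\hat u(\Gamma)\ne\hat u(\Gamma')\}}\le Cb^{1-d}V_{\Gamma\cup\Gamma'}(u).\tag{6}$$

**Step 2: counting boundary data.** Let $\mathcal F_z$ be the family of blocks meeting the open $2$-neighbourhood of $\partial P+z$. This neighbourhood is connected and contains $\partial D+z$. So $\mathcal F_z$ is connected under adjacency and covers $\partial D+z$.

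For $g:\mathcal F_z\to\{0,1\}$, let $k(g)$ be the number of adjacent pairs on which $g$ disagrees. These pairs determine $g$ up to a global flip. Hence at most $2(CL^d)^k$ functions have $k(g)=k$.

Consider the event that, for all $z\in Z$ and all such $g$,
$$M^t(D+z,g)\le m^{t+\delta}(D+z,g)+\beta K^2\delta^{-1}k(g)\log R.\tag{7}$$
If $k(g)=0$, then $g$ is constant and (7) is trivial. By Lemma 5 and Markov's inequality, the event fails with probability at most
$$R^d\sum_{k\ge1}2(CL^d)^kR^{-\beta k}\le(\kappa R^d)^{-1},$$
provided $\beta$ is a large enough constant. We always have $M^t(D+z,u)\le\kappa|D|$. So the failure event contributes at most $1$ to the expectation.

**Step 3: summing over translates.** Work on the event (7). Put
$$\Delta_z=\sum_{\partial D+z}|u-\hat u|,\qquad k_z=k(\hat u|_{\mathcal F_z}).$$
Use (3), then (7) with $g=\hat u$, and then test $m^{t+\delta}(D+z,\hat u)$ with $u$. This gives
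$$M^t(D+z,u)\le H^{t+\delta}_{D+z}(u)+2\kappa\Delta_z+C\delta^{-1}k_z\log R.$$
Now count multiplicities:

- An edge lies in $\mathcal E(D+z)$ for at most $|D|$ values of $z$.
- A vertex lies in $\partial D+z$ for at most $CL^{d-1}$ values of $z$.
- A block lies in $\mathcal F_z$ for at most $CbL^{d-1}$ values of $z$.

Everything involved lies in $W$ if $C_1$ is large. By (6) and $|D|\ge cL^d$,
$$\frac1{|D|}\sum_{z\in Z}M^t(D+z,u)\le H_W^t(u)+C\Big(\delta+\frac bL+\frac{b^{2-d}\log R}{\delta L}\Big)V_W(u).$$
The second term in the bracket is at most $2\delta$. The third is at most $(\delta L)^{1-d}\log R=\delta$. ∎

## 4. Proof of Theorem 1

**Step 1: comparing two scales.** We claim that there is $C_2$ such that, for $n\ge n_0$, $t\geq 0$ and $t'=t+C_2\delta_n\le1$,
$$T^t(n)\le T^{t'}(n^2)+C/n.\tag{8}$$

Let $D=D_n$. Let $\phi:\partial D\to\mathbb R$ be a subgradient of $M^t(D,\cdot)$ at $\ell_v$, and write $\langle\phi,g\rangle=\sum_{\partial D}\phi g$. By homogeneity,
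$$\langle\phi,g\rangle\le M^t(D,g)\ \text{ for all }g,\qquad\langle\phi,\ell_v\rangle=M^t(D,\ell_v).\tag{9}$$
Testing with constants gives $\sum\phi=0$. By (3), $|\phi|\le\kappa$.

Put $N=n^2$ and $Z=B(N+n)$. Let $u$ be a minimizer for $\tau^{t'}(N,N)$, extended by $\chi$. Define
$$\bar u(x)=\sum_{z\in Z}u(z+x).$$
Apply Proposition 6 with $L=n$, $R=n^3$ and $W=B(N+Cn)$. Take $C_2=3^{1/d}C_1$. By (9),
$$|D|^{-1}\mathbb E\langle\phi,\bar u\rangle\le\mathbb EH_W^{t'}(u)+1\le(2N)^{d-1}T^{t'}(N)+CnN^{d-2}.\tag{10}$$
The last step holds because $\nabla u=\nabla\chi$ outside $\mathcal E(B(N))$.

Next we show that $\bar u$ is almost affine, whatever the shape of the surface. For $x\in D$, the set $Z+x$ contains $B(N)$, which contains the support of $u-\chi$. So $\sum_{z\in Z}(u-\chi)(z+x)$ does not depend on $x\in D$. Consequently
$$\bar u(x)-\bar u(0)=\sum_{z\in Z}\big(\chi(z+x)-\chi(z)\big)=(2N)^{d-1}\,x\cdot v+O(N^{d-1}).$$
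Indeed, the middle sum counts, with a sign, the lattice points in a slab of base $(2N+2n)^{d-1}$ and thickness $|x\cdot v|\le n$. The counting error is $O(N^{d-1})$. Replacing the base by $(2N)^{d-1}$ costs $O(n^2N^{d-2})=O(N^{d-1})$.

Pairing with $\phi$ gives
$$\langle\phi,\bar u\rangle=(2N)^{d-1}M^t(D,\ell_v)+O(N^{d-1}n^{d-1}).$$
With (10), this yields $|D|^{-1}M^t(D,\ell_v)\le T^{t'}(N)+C/n$. Lemma 4 now proves (8).

**Step 2: iteration.** Apply (8) along $n_j=n^{2^j}$, starting from $t=0$. We have $\sum_j\delta_{n_j}\le C\delta_n$ and $\sum_j1/n_j\le C/n$. In particular, the accumulated value of $t$ stays below $1$ for large $n$. Since $T^t$ increases with $t$, we get $T(n)\le T^{C\delta_n}(n_j)+C/n$ for all $j$. Letting $j\to\infty$,
$$T(n)\le\nu_{C\delta_n}(v)+C/n.\tag{11}$$
So far we have not used (1).

**Step 3: conclusion.** Clearly $\tau^t\le\tau+tS$. By (F2), $\nu_t(v)\le\nu(v)+Ct$. Thus (11) gives $T(n)\le\nu(v)+C\delta_n$.

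For $h\ge n$, extending by $\chi$ shows that $\tau(n,h)\le\tau(n,n)$. Together with (F1), this gives
$$|\mathbb E\tau(n,h)-\nu(v)(2n)^{d-1}|\le Cn^{d-1}\delta_n.$$

Finally, fix a minimizer with $S(n,h)$ cut edges. Replacing $a_e$ by an independent copy $a_e'$ can increase $\tau$ only if $e$ is one of these edges. The increase is then at most $a_e'$. The Efron–Stein inequality gives
$$\operatorname{Var}\tau(n,h)\le\mathbb E[a_e^2]\;\mathbb ES(n,h)\le Cn^{d-1}.$$
Since $(d-1)/2\le d-2+1/d$, the theorem follows. ∎

## 5. The height of the surface

### A lower bound on the energy of any surface

Let $Q=\{0,\dots,r-1\}^d$. For $g:Q\to\mathbb R$, let $J_Q(g)\in\mathbb R^d$ be the vector whose $i$-th component is the sum of $\nabla g(e)$ over the edges $e\in\mathcal E(Q)$ parallel to $\mathbf e_i$. Define $J_{Q+z}$ in the same way.

**Lemma 7.** $\nu(J_Q(g))\le M(Q,g)$.

*Proof.* Assume $\xi=J_Q(g)\ne0$. For $z\in\mathbb Z^d$, let $u_z$ be a minimizer for $m(Q+z,g(\cdot-z))$. Let $w_z=u_z-g(\cdot-z)$ on $Q+z$, and $w_z=0$ elsewhere. Set $\Psi=\ell_\xi+\sum_zw_z$. Then $|\Psi-\ell_\xi|$ is bounded by a deterministic constant.

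For an edge $e$ parallel to $\mathbf e_i$, we have $\xi_i=\sum_{z:\,e\in\mathcal E(Q+z)}\nabla g(e-z)$. Hence
$$|\nabla\Psi(e)|\le\sum_{z:\,e\in\mathcal E(Q+z)}|\nabla u_z(e)|+\sum_{z:\,e\notin\mathcal E(Q+z)}|\nabla w_z(e)|.$$
In the second sum, $w_z$ is independent of $a_e$.

Take $D_n$ in the direction $\xi/|\xi|$. Multiply the inequality by $a_e$, sum over $e\in\mathcal E(D_n)$, and take expectations. Each $z$ contributes at most
$$\mathbb EH_{Q+z}(u_z)+2dK\,\mathbb E\sum_{\partial Q+z}|w_z|=M(Q,g).$$
Only $|D_n|+O(n^{d-1})$ values of $z$ contribute. Testing with $\Psi$ therefore gives
$$M(D_n,\ell_\xi)\le|D_n|\,M(Q,g)+O(n^{d-1}),$$
with a constant depending on $r$ and $g$. Apply Lemma 4 and let $n\to\infty$. ∎

For $u:\mathbb Z^d\to\{0,1\}$, let $U:\mathbb R^d\to\{0,1\}$ equal $u(x)$ on $x+[-\frac12,\frac12)^d$. Let $U_r=U*\rho_r$, where $\rho_r$ is the uniform probability density on $[-r/2,r/2]^d$.

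**Corollary 8.** Let $r$ be an integer with $L_0\le r\le R$ and $\delta=\delta(r,R)\le1$. Let $Y\subset\mathbb R^d$ be a box of diameter at most $R/2$. Let $W$ be a finite set containing all lattice points within distance $Cr$ of $Y$. Then every random $u:\mathbb Z^d\to\{0,1\}$ satisfies
$$\mathbb E\int_Y\nu(\nabla U_r)\le\mathbb EH_W(u)+C\delta\,\mathbb EV_W(u)+1.$$

*Proof.* Let $z(y)$ have components $\lfloor y_i-r/2\rfloor$, and let $Z=z(Y)$. For almost every $y$,
$$r^d\,\partial_iU_r(y)=\sum_{e\parallel\mathbf e_i}\omega_e(y)\nabla u(e).$$
Here $\omega_e(y)\in[0,1]$ is the area of the part of the plaquette dual to $e$ that lies in $y+[-r/2,r/2]^d$.

This weight equals $\mathbf 1_{\{e\in\mathcal E(Q+z(y))\}}$ unless $e$ is within distance $C$ of $\partial Q+z(y)$. For a given $e$, that happens for at most $Cr^{d-1}$ values of $z(y)$. Since $\nu$ is nonnegative and Lipschitz,
$$\int_Y\nu(\nabla U_r)\le r^{-d}\sum_{z\in Z}\nu(J_{Q+z}(u))+\frac Cr V_W(u).$$
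Now use Lemma 7, Proposition 6 and $1/r\le\delta$. ∎

### Proof of Theorem 2

We may assume that $n$ is large. Put $w_n=n\sqrt{\delta_n}$.

**Step 1: a patchwork of independent copies.** Placing many copies side by side makes the boundary errors in Corollary 8 negligible at all scales $r\le n$.

Let $N=n(2n+2d)$ and $A=\{y\in v^\perp:|y\cdot v_i|\le N\}$. Divide $A$ into congruent cubes $A_j$, $j\in\{0,\dots,2n-1\}^{d-1}$, of side $2n+2d$. Let $y_j$ be a lattice point nearest to the centre of $A_j$. The boxes $B(n)+y_j$ are disjoint. Define $u$ on them as follows, for $x\in B(n)$.

- If $j_1$ is even, let $u^{(j)}$ be $u_n$ computed from the capacities $(a_{y_j+e})_e$. Set $u(y_j+x)=u^{(j)}(x)$.
- If $j_1$ is odd, let $u^{(j)}$ be $u_n$ computed from the capacities $(a_{y_j-e})_e$. Set $u(y_j-x)=1-u^{(j)}(x)$.

Set $u=\chi$ elsewhere. The $u^{(j)}$ are i.i.d. copies of $u_n$.

Let $W=B(N+Cn)$. The cut edges of $u$ in $W$ that lie inside none of the boxes form a deterministic set. They lie within distance $C$ of the cell boundaries or of $v^\perp\setminus A$. So there are at most $C|A|/n$ of them. Theorem 1 and (F2) give
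$$\mathbb EH_W(u)\le(\nu(v)+C\delta_n)|A|,\qquad\mathbb EV_W(u)\le C|A|.\tag{12}$$

**Step 2: small tilt at every scale.** Let $A'$ be the cube concentric with $A$ of half-side $N+dn$. Let $Y=A'+[-2dn,2dn]v$. For integers $r\in[\sqrt n,n]$, put
$$\varepsilon_r=r^{-(d-1)/d}(\log n)^{1/d}\ge\delta_n.$$
We have $U_r=\chi$ where $|y\cdot v|\ge2dn$. The lateral boundary of $Y$ has area $O(|A|/n)$. By the divergence theorem,
$$\int_Y\nabla U_r=|A|\,v+O(|A|/n).$$
Combine this with (2), (12) and Corollary 8 for $R=n^3$. We obtain
$$\mathbb E\int_Y(|\nabla U_r|-\partial_vU_r)\le C\varepsilon_r|A|,\qquad\text{and hence}\qquad\mathbb E\int_Y|\nabla U_r|\le C|A|.$$
Let $\nabla'$ be the gradient along $v^\perp$. Then $|\nabla'U_r|^2\le2|\nabla U_r|(|\nabla U_r|-\partial_vU_r)$. Using Cauchy–Schwarz for the first bound below, we get
$$\mathbb E\int_Y|\nabla'U_r|\le C\sqrt{\varepsilon_r}\,|A|,\qquad\mathbb E\int_Y(\partial_vU_r)_-\le C\varepsilon_r|A|.\tag{13}$$

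Choose powers of two $r_0\in[w_n,2w_n)$ and $r_1\in(n/2,n]$. For large $n$ we have $\sqrt n\le r_0\le r_1$ and $n\varepsilon_{r_0}\le w_n$. The standard mollification bound and (12) give
$$\mathbb E\|U-U_{r_0}\|_{L^1(Y)}\le Cr_0\,\mathbb EV_W(u)\le Cw_n|A|.\tag{14}$$

**Step 3: the signed height.** This step is a multiscale Poincaré argument, as in [AKM]. For $y\in v^\perp$, define
$$\eta(y)=\int_{\mathbb R}(U-\chi)(y+sv)\,ds,\qquad\eta_r(y)=\int_{\mathbb R}(U_r-\chi)(y+sv)\,ds.$$
Then $\nabla\eta_r=\int\nabla'U_r\,ds$. By the symmetry of $\rho_r$, we also have $\eta_r(y)=\int\eta(y-\pi x)\rho_r(x)\,dx$, where $\pi$ is the projection onto $v^\perp$.

The density $\rho_{2r}$ is the average of the translates of $\rho_r$ by the vectors in $\{\pm r/2\}^d$. Therefore
$$\|\eta_{2r}-\eta_r\|_{L^1(A)}\le Cr\|\nabla\eta_r\|_{L^1(A')}.$$
Sum over dyadic $r$ between $r_0$ and $r_1$. Since $\sum_r r\sqrt{\varepsilon_r}\le Cw_n$, (13) and (14) give
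$$\mathbb E\Big[\|\eta-\eta_{r_1}\|_{L^1(A)}+n\|\nabla\eta_{r_1}\|_{L^1(A)}\Big]\le Cw_n|A|.$$

Pair each $j$ having $j_1$ even with $j'=j+(1,0,\dots,0)$. Put
$$\Theta_j=\min_{c\in\mathbb R}\|\eta-c\|_{L^1(A_j\cup A_{j'})}.$$
The Poincaré inequality for $\eta_{r_1}$ on each pair gives $\sum_j\mathbb E\Theta_j\le Cw_n|A|$.

It remains to control the constants $c$. Let $X_j=\sum_{B(n)}(u^{(j)}-\chi)$. By construction,
$$\int_{A_j}\eta=X_j+O(n^{d-1}),\qquad\int_{A_{j'}}\eta=-X_{j'}+O(n^{d-1}).$$
Thus $|X_j+X_{j'}|\le\Theta_j+Cn^{d-1}$. For i.i.d. variables $X,X'$, Jensen's inequality gives
$$\mathbb E|X|\le\mathbb E|X+\mathbb EX|+|\mathbb EX|\le\tfrac32\mathbb E|X+X'|.$$
Also $\|\eta\|_{L^1(A_j\cup A_{j'})}\le3\Theta_j+2|\int_{A_j}\eta|$. Summing over the pairs, we conclude that
$$\mathbb E\|\eta\|_{L^1(A)}\le Cw_n|A|.\tag{15}$$

**Step 4: overhangs.** Fix $y\in A$ and restrict all functions to the line $y+\mathbb Rv$. Let $G(s)=\max_{s'\le s}U_{r_0}(s')$. Then
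$$0\le G-U_{r_0}\le\int(\partial_vU_{r_0})_-\,ds,$$
and $G=U_{r_0}$ for $|s|\ge2dn$.

Let $\theta=\mathbf 1_{\{G>1/2\}}$. Since $U$ takes values in $\{0,1\}$, we have $|\theta-U|\le2|G-U|$. Since $\theta$ is nondecreasing, $\theta-\chi$ has constant sign. Therefore
$$\int|U-\chi|\,ds\le|\eta(y)|+2\int|U-\theta|\,ds\le|\eta(y)|+4\int|U-U_{r_0}|\,ds+Cn\int(\partial_vU_{r_0})_-\,ds.$$
Integrate over $A$ and use (13)–(15). This gives
$$\mathbb E\int_{A+\mathbb Rv}|U-\chi|\le Cw_n|A|.$$
The part of the integral over $A_j+\mathbb Rv$ is at least $\sum|u^{(j)}-\chi|-Cn^{d-1}$. This proves the first assertion.

**Step 5: the maximal height.** This is the usual density estimate; compare [DG]. Suppose $0<a_-\le a_e\le a_+$. For $s\ge0$, let
$$\Sigma_s=\{x\in B(n):u_n(x)=0,\ x\cdot v>s\},\qquad\Phi(s)=|\Sigma_s|.$$
The set $\Sigma_s$ avoids $\partial B(n)$. For $s\ge1$, at most $2d(\Phi(s-1)-\Phi(s))$ of its boundary edges are uncut.

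Changing $u_n$ to $1$ on $\Sigma_s$ swaps its cut and uncut boundary edges. By minimality, the cut ones number at most $a_+/a_-$ times the uncut ones. The isoperimetric inequality in $\mathbb Z^d$ now gives
$$\Phi(s)^{1-1/d}\le C(\Phi(s-1)-\Phi(s)).$$
Hence $\Phi(s-1)^{1/d}\ge\Phi(s)^{1/d}+c$ whenever $\Phi(s)\ge1$. So $\Sigma_s$ is empty for $s>C+C\Phi(0)^{1/d}$.

The same argument applies below the hyperplane. Thus all cut edges lie within distance $C+C(\sum|u_n-\chi|)^{1/d}$ of $v^\perp$. The first assertion and Jensen's inequality finish the proof. ∎

## 6. Proof of Theorem 3

Replacing $f$ by $s^{-p}f(x,s\,\cdot)$ with $s=\max(1,|\xi|)$, we may assume $|\xi|\le1$. We may also assume that $L$ is large. In this section let $Q=(0,L)^d$, $\ell_\xi(x)=\xi x$, and
$$I(u)=L^{-d}\int_Qf(x,\nabla u)\,dx,\qquad M(g)=\mathbb E\min_{u\in g+W_0^{1,p}(Q)}I(u).$$
The deterministic functional $M$ is convex and unchanged by adding constants.

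**Step 1: uniform concentration.** We claim that, for $\lambda\ge1$,
$$\mathbb E\sup_{\operatorname{Lip}(u)\le\lambda}\big(M(u)-I(u)\big)\le C\lambda^pL^{-1/3}.\tag{16}$$

Normalize $u(0)=0$ and put $b=L^{2/3}$. Classify $u$ by its values on $b\mathbb Z^d\cap\overline Q$, rounded to multiples of $\lambda b$. Neighbouring rounded values differ by a bounded number of steps. So there are at most $\exp(CL^{d/3})$ classes $\mathcal C$, each of diameter at most $C\lambda b$ in the supremum norm.

If $u$ and $g$ lie in the same class, interpolate between them in a boundary layer of width $b$. The result is $C\lambda$-Lipschitz, so
$$\min_{g+W_0^{1,p}(Q)}I\le I(u)+C\lambda^pL^{-1/3}.$$

Divide $Q$ into $m^d$ equal cubes, with $m=\lfloor L^{2/3}\rfloor$. As in [AS], trim a layer of width $1/2$ from each. Let $I^\circ$ be the contribution of the trimmed cubes to $I$. On $\lambda$-Lipschitz maps, $0\le I-I^\circ\le C\lambda^pL^{-1/3}$. Put $Y_{\mathcal C}=\inf_{\mathcal C}I^\circ$. For $u\in\mathcal C$ we obtain
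$$M(u)-I(u)\le\mathbb EY_{\mathcal C}-Y_{\mathcal C}+C\lambda^pL^{-1/3}.$$

The variable $Y_{\mathcal C}$ depends on $m^d$ independent pieces of the environment. Each piece changes it by at most $C\lambda^pm^{-d}$. By the bounded differences inequality and a union bound,
$$\mathbb E\max_{\mathcal C}(\mathbb EY_{\mathcal C}-Y_{\mathcal C})\le C\lambda^pm^{-d/2}L^{d/6}\le C\lambda^pL^{-d/6}.$$
Since $d\ge2$, this proves (16).

**Step 2: a Lipschitz near-minimizer at a large scale.** Let $R\gg L$ be an integer. Let $w$ minimize $R^{-d}\int_{(0,R)^d}f(x,\xi+\nabla w)$ among $R\mathbb Z^d$-periodic maps. The minimum is at most $2\Lambda$, and its expectation is at most $F_R(\xi)$.

We use the interior higher integrability theorem [Gi, Theorem 6.7]. It provides $\gamma>0$ and $C$, depending only on $d,k,p,\Lambda$, such that a local minimizer $u$ on a ball $B_{2r}$ satisfies
$$\Big(r^{-d}\int_{B_r}|\nabla u|^{p+\gamma}\Big)^{p/(p+\gamma)}\le Cr^{-d}\int_{B_{2r}}(1+|\nabla u|^p).$$
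Apply this to $\ell_\xi+w$ and the periodized integrand, with $r=R/8$. It gives $R^{-d}\int_{(0,R)^d}|\nabla w|^{p+\gamma}\le C$.

Now use Lipschitz truncation, with $\lambda\ge2$. The map $w$ is $Cc\lambda$-Lipschitz on the set where the maximal function of $|\nabla w|$ is at most $c\lambda$. The complement of this set has volume fraction at most $C(c\lambda)^{-p-\gamma}$. Fix $c$ small, and extend $w$ from this set to a periodic $(\lambda/2)$-Lipschitz map $\tilde w$. Then $u=\ell_\xi+\tilde w$ is $\lambda$-Lipschitz, and
$$\mathbb E\,R^{-d}\int_{(0,R)^d}f(x,\nabla u)\le F_R(\xi)+C\lambda^{-\gamma}.\tag{17}$$

**Step 3: averaging over translates.** Let
$$\bar u=R^{-d}\sum_{z\in\{0,\dots,R-1\}^d}u(z+\cdot).$$
The map $\bar u-\ell_\xi$ is $\mathbb Z^d$-periodic and $\lambda$-Lipschitz. So it is within $C\lambda$ of a constant. Interpolating in the unit layer around $Q$ gives
$$F_{L+2}(\xi)\le M(\bar u)+C\lambda^p/L.$$
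By convexity, $M(\bar u)\le R^{-d}\sum_zM(u(z+\cdot))$. Take expectations, apply (16) in each cube $Q+z$, and use (17). This yields
$$F_{L+2}(\xi)\le F_R(\xi)+C\lambda^{-\gamma}+C\lambda^p\big(L^{-1/3}+L/R\big).$$
Let $R\to\infty$ and choose $\lambda=L^{1/(3(p+\gamma))}$. The theorem follows with $\alpha=\gamma/(3(p+\gamma))$. ∎
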